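# An h-principle for branched coverings and the quasiregular ellipticity of closed manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed, simply connected, formal $n$-manifold is quasiregularly elliptic if and only if its real cohomology algebra embeds in $\Lambda^*\mathbb R^n$. This is the converse of the Heikkilä–Pankka theorem for formal manifolds. It shows that Gromov's two notions of ellipticity agree for these manifolds. The proof rests on an h-principle: a Lipschitz map from $\mathbb R^n$ of uniformly positive degree can be replaced by a branched covering of bounded length distortion. The same method shows that every $\pi_1$-surjective map of closed $n$-manifolds of degree at least $d(n)$ is homotopic to a branched covering.

## 1. Introduction

Throughout, $n\ge4$ and manifolds are connected and oriented. Closed manifolds in the theorems are smooth. They carry a Riemannian metric and the PL structure of a smooth triangulation. A closed $n$-manifold $N$ is called

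- *quasiregularly elliptic* if there is a nonconstant continuous $f\in W^{1,n}_{\rm loc}(\mathbb R^n,N)$ with $|Df|^n\le KJ_f$ a.e.;
- *BLD-elliptic* if there is a discrete open map $\mathbb R^n\to N$ that changes the length of every path by at most a fixed factor;
- *elliptic* if there is a Lipschitz map $f:\mathbb R^n\to N$ with $\limsup_{r\to\infty} r^{-n}\int_{B(0,r)}f^*\mathrm{vol}>0$.

We call $N$ *uniformly elliptic* if there are a Lipschitz map $f:\mathbb R^n\to N$ and $r>0$ with
$$\inf_{x\in\mathbb R^n}\int_{B(x,r)}f^*\mathrm{vol}>0. \tag{1}$$
BLD-ellipticity implies the other three properties [MV], and uniform ellipticity implies ellipticity.

Gromov [G, §2.E, §6.D] suggested that ellipticity and quasiregular ellipticity are related. Whether they coincide for closed manifolds is the main open question in the work of Manin and Prywes [MP]. That paper also records Pankka's suggestion that quasiregular ellipticity implies BLD-ellipticity.

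### Previous results

Le Donne and Pankka [LDP] proved that closed BLD-elliptic manifolds have virtually abelian fundamental group. Manin and Prywes [MP] extended this to elliptic and quasiregularly elliptic manifolds.

If $N$ is quasiregularly elliptic, then $H^*(N;\mathbb R)$ embeds in $\Lambda^*\mathbb R^n$ as a graded algebra. This is due to Heikkilä and Pankka [HP], following Prywes [Pr]. Berdnikov, Guth and Manin [BGM] proved the same for elliptic manifolds. They also proved that a simply connected formal manifold with such an embedding is elliptic.

Far less was known about the existence of quasiregular maps. In dimension four, Piergallini and Zuddas [PZ] constructed branched coverings from $T^4$ onto the standard simply connected manifolds with $b_2^\pm\le3$. Bais, Piergallini and Zuddas treated smooth structures without 1- and 3-handles (see [MP, §1.3]). In higher dimensions there were few examples, such as tori, products of spheres, and $\mathbb{CP}^m$ [LP]. For every known example, the map factors through a torus [MP, §1.7].

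### New results

**Theorem A.** *Let $N$ be a closed $n$-manifold with finite fundamental group and formal universal cover $\tilde N$. The following are equivalent:*

1. *$N$ is BLD-elliptic;*
2. *$N$ is quasiregularly elliptic;*
3. *$N$ is elliptic;*
4. *$H^*(\tilde N;\mathbb R)$ embeds in $\Lambda^*\mathbb R^n$ as a graded algebra.*

The new implication is (4)⇒(1). Formality is automatic if $n\le6$ or if $N$ is Kähler. The next theorem does not assume it.

**Theorem B.** *Let $N$ be a closed $n$-manifold. If $n=4$, assume that $\pi_1(N)$ is not virtually $\mathbb Z^4$. Then $N$ is BLD-elliptic if and only if it is uniformly elliptic.*

In particular, such an $N$ is BLD-elliptic whenever it receives a map of nonzero degree from a closed BLD-elliptic manifold. So, outside the stated exception, BLD-ellipticity is a homotopy invariant.

**Theorem C.** *There is a number $d(n)$ such that every $\pi_1$-surjective map of closed $n$-manifolds of degree at least $d(n)$ is homotopic to a PL branched covering.*

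Edmonds [E] proved this in dimension three, with $d(3)=3$. Theorem C implies that every closed smooth $n$-manifold is a branched cover of $S^n$ of degree $d(n)$. Alexander's theorem [A] gives no bound on the degree, and Piergallini [Pi] obtained degree four for $n=4$. I know of no earlier bound for $n\ge5$. We do not try to optimize $d(n)$.

Theorem C also gives a branched covering $T^4\to\#^3(S^2\times S^2)$. This agrees with [PZ, HP] and, like those papers, contradicts the earlier assertion in [PS].

**Corollary D.**

1. *A closed simply connected smooth 4-manifold is quasiregularly elliptic if and only if $b_2^+,b_2^-\le3$, whatever its smooth structure.*
2. *A closed simply connected 5-manifold is quasiregularly elliptic if and only if $b_2\le4$.*
3. *Simply connected rational homology spheres and simply connected compact symmetric spaces are BLD-elliptic.*
4. *There is a closed BLD-elliptic 9-manifold that receives no map of nonzero degree from $T^9$.*
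5. *If $\Sigma$ is a simply connected rational homology $n$-sphere and $2\le k\le n-1$, then $(T^{n-k}\times S^k)\#\Sigma$ is BLD-elliptic.*

Parts 4 and 5 settle two of the three test cases in [MP, §1.7]. We do not settle Gromov's question for all closed manifolds. Apart from the four-dimensional exception, Theorem B reduces the equivalence of all these notions to one remaining problem: whether ellipticity and quasiregular ellipticity each imply (1).

### Method

We start with a PL map that embeds every simplex. We cut the orientation-reversing simplices into tiles and cancel each tile against an orientation-preserving copy. This local version of Alexander's construction [A] gives a branched covering, but adds 1-handles to the domain.

We then cancel the handles by surgery on circles that doubly cover arcs, as in the Montesinos trick [Mo]. The circles are found by Hurwitz moves. The copies of the tiles are supplied by Hall's marriage theorem, in the spirit of Whyte [Why].

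We use standard PL topology from [RS, Hu]: general position, regular neighbourhoods and handle cancellation. We also use that homotopic embedded circles in a manifold of dimension at least four are ambient isotopic with compact support.

## 2. Uniform PL constructions

The *valence* of a triangulation is the largest number of simplices at a vertex. All our triangulations have finite valence, and distances are measured with regular unit simplices. The target $N$ has a finite triangulation.

A subdivision is *uniform* if it subdivides the simplices according to finitely many patterns. A map is *uniform* if it is simplicial for uniform subdivisions of its source and target. For a PL map to $N$, this means that its restrictions to simplices come from a finite list. Uniform homeomorphisms are bi-Lipschitz.

A family of compact polyhedra is *uniform* if its members have bounded diameter, each simplex meets boundedly many of them, and all are subcomplexes of one uniform subdivision.

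Finitely many subpolyhedra of the standard simplex are subcomplexes of one subdivision that is invariant under all permutations of the vertices. Copies of such a subdivision fit together. Hence finitely many uniform objects have a common uniform subdivision.

We use two elementary principles. The first is familiar from the mosaic maps of [Ma].

**(F) Finiteness.** Suppose that a construction with uniform data must be carried out in each of a family of regions of bounded size. Only finitely many isomorphism types of data occur. We choose one solution for each type, and then the output is uniform.

**(C) Colouring.** A uniform family can be coloured with finitely many colours so that members of one colour are farther apart than a prescribed distance. Suppose that interacting choices take place in regions whose size is bounded in advance. We can then make them one colour at a time, using (F) in each round.

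On a compact manifold all uniformity requirements are vacuous.

A *PL branched covering* is a map which, for suitable triangulations, is simplicial and maps every $n$-simplex onto an $n$-simplex preserving orientation. Such a map is discrete and open, and is a covering over the complement of the $(n-2)$-skeleton. If it is uniform, its derivative and the inverse of its derivative are bounded, so it is BLD [MV].

A *folded map* $g:M\to N$ is a uniform map whose restriction to each $n$-simplex is a PL embedding. An $n$-simplex is *positive* or *negative* according as $g$ preserves or reverses its orientation. We work in two settings:

- **(I)** $M$ is closed, $g$ is $\pi_1$-surjective, and $Y=N$.
- **(II)** $M=\mathbb R^n$, with a uniform subdivision of the standard triangulation of the unit cubical grid, and $Y$ is the universal cover of $N$.

We also write $g$ for a lift $M\to Y$. A path in the source is *neutral* if its image in $N$ is a null-homotopic loop. Two points in a fibre of $g:M\to Y$ are always joined by a neutral path. In setting (II), the straight segment is one.

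## 3. Removing the negative simplices

A *pairing* for $g:M\to Y$ consists of uniform families of PL $n$-balls, the *tiles* $D_i$ and their *partners* $D_i'$, with the following properties.

- **(P1)** Each tile lies in a negative simplex. The tiles have disjoint interiors and cover the negative simplices.
- **(P2)** The partners are pairwise disjoint. Each $D_i'$ lies in the interior of a positive simplex, at bounded distance from $D_i$, and $g(D_i')=g(D_i)$.
- **(P3)** Each $y\in g(D_i)$ has at least three *free* preimages at bounded distance from $D_i$. A point is free if it lies in the interior of a positive simplex and in no partner.

**Proposition 1.** *If a folded map $g$ has a pairing, then there is a uniform PL branched covering $M\to N$. In setting (I) it can be chosen homotopic to $g$.*

*Proof.* For each $i$, fix three free points in one fibre as in (P3). From now on all maps go to $N$.

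### Step 1. A branched covering from $M$ with 1-handles attached

Choose disjoint regular neighbourhoods $E_i$ of the partners. Take them inside the open positive simplices and disjoint from the chosen free points. Choose PL $n$-balls $\Delta_i\subset\operatorname{int}D_i$. There are PL homeomorphisms of annuli
$$\kappa_i:D_i\setminus\operatorname{int}\Delta_i\to E_i\setminus\operatorname{int}D_i',\qquad g\kappa_i=g\ \text{ on }\partial D_i.$$
The identification $D_i\to D_i'$ given by $g$ reverses orientation. The map $\kappa_i$ agrees with it on $\partial D_i$, but sends the inner collar to the outer collar. Hence $\kappa_i$ preserves orientation.

Extend $\kappa_i|\partial\Delta_i$ by coning to a homeomorphism $\lambda_i:\Delta_i\to E_i$, which reverses orientation. Define $g_1$ to be $g\kappa_i$ on $D_i\setminus\operatorname{int}\Delta_i$, to be $g\lambda_i$ on $\Delta_i$, and to be $g$ elsewhere. Both $g$ and $g_1$ map $D_i$ into the ball $g(E_i)$. They are therefore homotopic relative to the complement of the open tiles.

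The map $g_1$ reverses orientation only on the disjoint balls $\Delta_i$. Remove the interiors of all $\Delta_i$ and $E_i$, and glue $\partial\Delta_i$ to $\partial E_i$ by $\lambda_i$. This gives a connected oriented manifold $X$, and $g_1$ induces a uniform PL branched covering
$$F:X\to N.$$

Join corresponding points of $\partial D_i$ and $\partial D_i'$ by a neutral path of bounded length. Prolong it inside $D_i$ and $E_i$ to a path $\alpha_i$ from a point $p\in\partial\Delta_i$ to $\lambda_i(p)$. This path is neutral for $g_1$. By general position and (C), we may make the $\alpha_i$ a uniform family of disjoint arcs whose interiors miss all $\Delta_j$ and $E_j$.

Let $V_i\subset M$ be disjoint regular neighbourhoods of the sets $\Delta_i\cup\alpha_i\cup E_i$. They are balls. Let $V_i^X$ be the corresponding subsets of $X$. The arc $\alpha_i$ closes up to a circle $t_i\subset V_i^X$ which crosses the glued sphere once, and $F(t_i)$ is null-homotopic. Handle cancellation gives:

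$$\text{surgery on }t_i\text{, with any framing, turns }V_i^X\text{ into a ball.}\tag{2}$$

Subdivide so that $F$ is simplicial. Let $X^*$ and $N^*$ be the 2-skeleta of the dual cell decompositions. Move the three free points chosen for $i$ to three distinct vertices $x_i,x_i',x_i''$ of $X^*$ in one fibre of $F$. Pushing neutral paths off the removed balls shows that these vertices are joined by neutral edge paths of bounded length. Also, $t_i$ is freely homotopic to a neutral edge loop of bounded length at $x_i$.

### Step 2. Separating the branch values

Let $\rho$ be an $(n-2)$-simplex of $X$, with dual 2-cell $\rho^*$. The join $\partial\rho*\rho^*$ is the closed star of the barycentre of $\rho$ in the barycentric subdivision. These joins cover $X$ and have disjoint interiors.

On each of them, $F$ is the join of an isomorphism on $\partial\rho$ with a map $\rho^*\to(F\rho)^*$. The latter is the cone on a covering of circles of bounded degree $j_\rho$. Replace this cone by a PL branched covering of discs with the same boundary values and $j_\rho-1$ simple branch points. Its branch values can be any distinct interior points. Extend over the joins.

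Given $R$, principle (C) lets us choose the branch values so that the resulting branched covering $F_R$ is uniform and satisfies:

$$\text{distinct branch points in }X^*\text{ at distance at most }R\text{ have distinct images.}\tag{3}$$

The map $F_R$ is homotopic to $F$ and equals $F$ on the dual 1-skeleton. It has finitely many branch values $c$ in $N^*$. Let $\mathcal B\subset N$ be the union of the $(n-3)$-skeleton and the corresponding cones $\partial(F\rho)*c$. Then $F_R$ is a covering over $N\setminus\mathcal B$. Near a branch point in $X^*$, it is the product of a twofold branched covering of a disc with the identity of $D^{n-2}$.

### Step 3. Representing $t_i$ by a circle that doubly covers an arc

The *size* of a path in $N^*$ is the least number of pieces, each contained in one 2-cell, into which it can be cut. Lifts of a path of size $s$ have diameter at most $Cs$, with $C$ independent of $R$.

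Let $J$ be a PL path in $N^*$ from a vertex to a branch value, meeting no branch value before its end. Suppose that two distinct lifts $J_1,J_2$ end at the same branch point. We call $J_1J_2^{-1}$ a *vanishing path* with *guide* $J$, and give it the size of $J$. It joins two distinct points of a fibre.

In (a)–(c) below, homotopies fix endpoints and stay in regions of bounded size. All bounds are independent of $R$.

**(a)** *A neutral edge path of bounded length is homotopic to a product of boundedly many vanishing paths of bounded size.*

Its image is one of finitely many null-homotopic edge loops in $N^*$. In the 1-skeleton, the image is therefore homotopic to a bounded product of loops $w(\partial e)^{\pm1}w^{-1}$, where $e$ is a 2-cell and $w$ has bounded length. Lift this product.

Each lift of $(\partial e)^{\pm1}$ joins two points of a fibre in a single 2-cell $\tilde e$ of $X^*$. The vanishing paths in $\tilde e$ connect all points of this fibre in $\tilde e$, because the monodromy of $\tilde e\to e$ is transitive and generated by meridians. Since $\tilde e$ is a disc, the lift is homotopic to a product of fewer than $\deg(\tilde e\to e)$ of them. Prefixing their guides by $w$ proves (a).

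**(b)** *Let $u$ from $x$ to $x'$ and $v$ from $x'$ to $x''$ be vanishing paths of size at most $s$, where $x,x',x''$ are distinct. If $R\ge10Cs$, then $uv$ is homotopic to a vanishing path of size at most $3s+1$.*

Let $J,J'$ be the guides, and let $b$ be the branch point of $u$. Let $\mu$ be the loop that follows $J$ almost to its end, circles the branch value once, and returns. The lift of $\mu$ from $x$ is homotopic to $u$.

The lift of $J$ from $x''$ does not end at $b$, since only two lifts do. It ends within distance $R$ of $b$, so by (3) its endpoint is not a branch point. Hence the lift of $\mu$ from $x''$ is a null-homotopic loop. The lifts of $\mu J'$ from $x$ and $x''$ now form a vanishing path homotopic to $uv$.

**(c)** *Consider a connected graph with at least three vertices, formed by boundedly many vanishing paths of bounded size. If $R$ is large enough, every edge path of bounded length in this graph with distinct endpoints is homotopic to a vanishing path of bounded size.*

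Applying (b) along simple paths, we may assume that any two vertices are joined by an edge. If three consecutive vertices of the given path are distinct, (b) shortens it.

Otherwise the path alternates between two vertices $x,x'$ and has odd length. If it has more than one edge, it begins with three edges $uvw$ leading from $x$ to $x'$. Take an edge $e$ from $x'$ to a third vertex. By (b), the paths
$$we,\qquad v(we),\qquad u(vwe),\qquad (uvwe)e^{-1}$$
are in turn homotopic to vanishing paths. This again shortens the path.

The number of applications of (b) is bounded independently of $R$, and hence so are all the sizes. One value of $R$ therefore justifies all the applications. This proves (c).

Apply (a) to the loop representing $t_i$ and to the paths from $x_i$ to $x_i'$ and $x_i''$. This gives a graph as in (c). Fix $R$ large enough for all $i$, and rename $F_R$ as $F$.

If $e$ is an edge starting at $x_i$, then (c) shows that $t_ie$ is homotopic to a vanishing path $u$. Thus $t_i\simeq ue^{-1}$, where $u$ and $e$ have the same endpoints. Concatenate the reversed guide of $u$ with the guide of $e$. We obtain a path $K_i$ with two lifts that start at a common branch point, end at a common branch point, and differ at all other times. Together these lifts form a loop freely homotopic to $t_i$ within a bounded region.

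By (F), we may assume that only finitely many different paths $K_i$ occur. Colour the indices so that nearby loops have different colours. For each pair consisting of a path and a colour, perturb the path, sliding its endpoints along $\mathcal B$ and keeping its interior off $\mathcal B$. By general position, these finitely many paths become disjoint embedded arcs that miss the finitely many curves $F(t_j)$.

The lifts follow the perturbation. They form a uniform family of disjoint embedded circles $\gamma_i$, disjoint from all $t_j$. Each $\gamma_i$ doubly covers an arc $K_i$ and is homotopic to $t_i$ in an open set $U_i$ of bounded diameter.

### Step 4. Moving $\gamma_i$ to $t_i$

Delete from $U_i$ all circles $\gamma_j,t_j$ with $j\ne i$. They have codimension at least three, so $\gamma_i$ and $t_i$ remain homotopic. Since $n\ge4$, a compactly supported PL isotopy of this open set carries $\gamma_i$ to $t_i$. Choose its final map $h_i$ using (F).

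Colour the indices so that the sets $U_i$ of one colour are disjoint, and compose the $h_i$ one colour at a time. Each $h_i$ fixes all the other circles. The composite $h$ is therefore a uniform homeomorphism of $X$, isotopic to the identity, with $h(\gamma_i)=t_i$ for every $i$.

### Step 5. Surgery

Let $B_i$ be a thin regular neighbourhood of $K_i$, and let $T_i$ be the component of $F^{-1}(B_i)$ containing $\gamma_i$. We choose these uniformly, with $h(T_i)\subset\operatorname{int}V_i^X$.

The ball $B_i$ consists of two balls about the ends of $K_i$, joined by a tube missing $\mathcal B$. Each end ball meets $\mathcal B$ in an unknotted disc. Hence
$$(B_i,B_i\cap\mathcal B)\cong(D^2,\text{two points})\times D^{n-2},$$
and $T_i\to B_i$ is the double cover branched along these two discs.

Here is a model. Let $I=[-1,1]$ and $H=I^2\times I^{n-1}$. Let $\iota$ change the signs of the second and third coordinates. Write
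$$\partial H=T\cup T',\qquad T=\partial I^2\times I^{n-1},\qquad T'=I^2\times\partial I^{n-1}.$$
Then $T_i\to B_i$ is equivalent to $T\to T/\iota$. The quotient $\partial H/\iota$ is a PL sphere and $T/\iota$ is a PL ball, so $T'/\iota$ is also a PL ball. The identification of its boundary with $\partial B_i$ extends to a homeomorphism $T'/\iota\to B_i$.

Replace each $T_i$ by a copy of $T'$, mapped by $T'\to T'/\iota\to B_i$. We obtain a uniform PL branched covering $F':X'\to N$, where $X'$ is the result of surgery on all the $\gamma_i$.

The homeomorphism $h$ identifies $X'$ uniformly with the result of surgery on the $t_i$. By (2), this is $M$ with each $V_i$ replaced by another ball. Extending the boundary identifications over these balls, using (F), gives a uniform homeomorphism $M\to X'$. Its composite with $F'$ is the required branched covering.

In setting (I), let $W$ be the cobordism from $M$ to $X'$ formed by the 1-handles of Step 1 and the 2-handles of Step 5. The maps $g_1$ and $F'$ extend over $W$, because each surgery changed the map only within a ball of $N$, and Step 2 was a homotopy. By Step 4 the handles cancel, so $W\cong M\times[0,1]$ relative to $M$. Under the resulting identification of $X'$ with $M$, the map $F'$ is homotopic to $g$. ∎

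## 4. Finding the partners

Let $g:M\to Y$ be folded. Suppose that the $n$-simplices of $M$ are partitioned into *blocks* of bounded diameter. Suppose also that there is a symmetric relation of being *neighbours*, such that each block has at most $3^n$ neighbours, itself included, all at bounded distance.

For a set $S$ of blocks, let $S^+$ be the set of their neighbours. For a block $q$ and $y\in Y$, put
$$p_q(y)=\#\{\sigma\in q\text{ positive}:y\in g(\operatorname{int}\sigma)\},\qquad \nu_q(y)=\#\{\sigma\in q\text{ negative}:y\in g(\sigma)\}.$$
Let $A=n2^n+9^n$.

**Proposition 2.** *Suppose that*
$$\sum_{q\in S^+}p_q(y)\ \ge\ \sum_{q\in S}\bigl(\nu_q(y)+A\bigr)\tag{4}$$
*for every $y\in Y$ and every finite set $S$ of blocks $q$ with $\nu_q(y)>0$. Then $g$ has a pairing.*

*Proof.* **Quotas.** Lift to $Y$ a triangulation of $N$ in which all sets $g(\sigma)$ and $g(\partial\sigma)$ are subcomplexes. Let $y$ be a vertex. By (4) and Hall's theorem for locally finite graphs, there are integers $u_{qq'}(y)\ge0$, zero unless $q$ and $q'$ are neighbours, such that
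$$\sum_{q'}u_{qq'}(y)\ge\nu_q(y)+A\ \text{ if }\nu_q(y)>0,\qquad \sum_qu_{qq'}(y)\le p_{q'}(y).\tag{5}$$
These integers are bounded. Extend them linearly over the simplices of $Y$. If $y$ lies in an open simplex with vertex $v$, then $\nu_q(y)\le\nu_q(v)$ and $p_q(y)\ge p_q(v)$. Hence (5) holds at every $y\in Y$.

**The induction.** We treat the negative simplices in finitely many rounds. Simplices treated in the same round are so far apart that their blocks have no common neighbour. Each negative simplex $\sigma$ will be tiled by its $n$-dimensional intersections with the cubes of a fine affine grid. The *walls* of $\sigma$ are its intersections with the grid hyperplanes.

Let $w_{qq'}(y)$ count the tiles made so far in $q$ whose image contains $y$ and whose partner lies in $q'$. We keep the partners disjoint and maintain two conditions:

- **(i)** $w_{qq'}\le u_{qq'}$ everywhere.
- **(ii)** For each $q$ and $j$, the points lying in the images of the walls of at least $j$ different simplices of $q$ form a polyhedron $Y_{q,j}$ of dimension at most $n-j$. In particular, $Y_{q,n+1}$ is empty.

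A point of a tiled simplex lies in one tile if it is off the walls, and in at most $2^n$ tiles otherwise. So (ii) gives
$$\sum_{q'}w_{qq'}(y)\le\nu_q(y)+n2^n.$$
If $\nu_q(y)>0$, then by (5) some neighbour $q'$ satisfies
$$u_{qq'}(y)-w_{qq'}(y)\ge3^n.\tag{6}$$
By (i) and the second inequality in (5), this block $q'$ contains at least $3^n$ free preimages of $y$.

Now let $\sigma\in q$ be a simplex to be treated. The functions $u_{qq'}$ are continuous and the existing partners are closed. Therefore each $y\in g(\sigma)$ has a neighbourhood $U_y$, with an associated block $q'$, such that:

- $u_{qq'}-w_{qq'}\ge2^n$ on $U_y$;
- there are $3^n$ positive simplices of $q'$, each containing a free homeomorphic preimage of $U_y$.

Choose the grid so fine that the image of each tile lies in some $U_y$. Translate it generically, so that its hyperplanes cut each polyhedron $(g|\sigma)^{-1}(Y_{q,j})$ in a set of smaller dimension. This preserves (ii).

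Choose partners for the new tiles in turn. A tile touches at most $3^n-1$ other tiles of $\sigma$. So we can put its partner in one of its $3^n$ available simplices that has not been used for any of these tiles. Tiles of $\sigma$ that do not touch have disjoint images. Thus the partners remain disjoint. At most $2^n$ new tiles cover any point of $Y$, so (i) is preserved.

By (F) and (C), the resulting families are uniform. They satisfy (P1) and (P2). After the last round, (6) and the count following it give (P3). ∎

## 5. General position and the proof of Theorem C

For a simplex $\tau$ of $N$, let $O(\tau)$ be the union of the open stars of its vertices. This is a contractible open set.

**Lemma 3.** *Let $f:M\to N$ be a simplicial map of $n$-manifolds of valence at most $a$. There are a uniform subdivision of $M$, of valence at most $b(n,a)$, and a folded map $f_1$ on it such that $f_1(\sigma)\subset O(f\sigma)$ for every original simplex $\sigma$. In particular, $f_1\simeq f$.*

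*Proof.* We construct a finite-to-one PL map by induction over the skeleta. A finite-to-one PL map $\partial\sigma\to O(f\sigma)$ extends over $\sigma$ by contractibility. Since $\dim\sigma\le n$, general position relative to $\partial\sigma$ makes the extension finite-to-one.

Choose one extension for each isomorphism type of the boundary map and the target neighbourhood. By induction, these types form a finite list depending only on $n$ and $a$. Take a symmetric subdivision of the standard $n$-simplex on whose simplices all the chosen maps are injective. Use it on every $n$-simplex of $M$. ∎

**Lemma 4.** *Let $f:M\to N$ be folded, let $M$ have valence at most $b$, and put $\beta=n^2b$. For every $R$ there are folded maps $g$, on the same triangulation, with the same signs and arbitrarily uniformly close to $f$, with the following property. For every $y\in N$, a set of diameter at most $R$ contains at most $\beta$ of the $n$-simplices $\sigma$ with $y\in g(\partial\sigma)$.*

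*Proof.* Consider the tuples $(\rho_0,\dots,\rho_n)$ of pairwise disjoint $(n-1)$-simplices whose union has diameter at most $R$. It suffices to arrange that $\bigcap_jg(\rho_j)=\emptyset$ for each tuple. Indeed, a maximal disjoint family of $(n-1)$-simplices in the given set whose images contain $y$ then has at most $n^2$ vertices in total. Every $\sigma$ in question contains one of these vertices.

Colour the tuples so that tuples of one colour are disjoint. Cover $N$ by finitely many compact sets $L$, each in the interior of a compact polyhedron $L'$ contained in a PL chart. We treat one colour and one $L$ at a time.

Given vectors $v_0,\dots,v_n\in\mathbb R^n$, define a simplexwise linear function $u:M\to\mathbb R^n$. It equals $v_j$ at the vertices of the $j$th member of each tuple of this colour, and zero at all other vertices.

Pass to fine uniform subdivisions in which the current map $f$ is simplicial, $L'$ is a subcomplex, and the chart is simplexwise linear near $L'$. In the chart, move the image of each vertex $w\in f^{-1}(L')$ by $u(w)$, and extend linearly. On $\rho_j\cap f^{-1}(L')$ the new map is $f+v_j$.

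Only finitely many local configurations occur. So for small $v_j$, the new map is uniform, embeds each original simplex with the same sign, and preserves the disjointness already achieved.

Within $L$, the images of all the $j$th members lie in a fixed finite union of hyperplanes, translated by $v_j$. Generic translates of $n+1$ hyperplanes in $\mathbb R^n$ have no common point. Thus a generic choice removes all intersections in $L$ for this colour. Finitely many such steps finish the proof. ∎

**Proof of Theorem C.** A closed smooth $n$-manifold has arbitrarily fine smooth triangulations of valence at most a constant $a(n)$. This follows from Whitney's construction [Whi, Ch. IV.B]; see also [NRS].

Choose such triangulations and a simplicial approximation of the given map. Apply Lemma 3, and then Lemma 4 with $R=\operatorname{diam}M$. We get a homotopic folded map $g$, with $\beta$ depending only on $n$.

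Use a single block $q$. Compute the degree at a generic point near $y$. This signed count differs from $p_q(y)-\nu_q(y)$ only through simplices with $y\in g(\partial\sigma)$. Hence
$$p_q(y)-\nu_q(y)\ge\deg g-\beta.$$
If $\deg g\ge d(n):=A+\beta$, then (4) holds, and Propositions 2 and 1 apply. ∎

## 6. Proof of Theorem B

Let $N$ be uniformly elliptic. Since $N$ is elliptic, $\pi_1(N)$ is virtually $\mathbb Z^k$ with $k\le n$ [MP, §1.2].

Suppose that $k=n$, so that $n\ge5$. An elliptic manifold with this fundamental group is aspherical [G, 2.45]. Thus a finite cover of $N$ is a homotopy torus. Every PL homotopy torus of dimension at least five has a finite cover PL homeomorphic to $T^n$ [Wa, §15A]. Hence $N$ is BLD-elliptic.

From now on $k<n$. We verify (4) in setting (II).

### Preparation

Let $f$ satisfy (1). By averaging, (1) is equivalent to a positive lower bound for the mean of $f^*\mathrm{vol}$ over all sufficiently large balls, or cubes. By Stokes' theorem, this property is unaffected if we change $f$ by a Lipschitz homotopy, or replace $\mathrm{vol}$ by another smooth $n$-form with positive integral.

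Triangulate $N$ finely, rescale the domain, take a simplicial approximation, and apply Lemma 3. The new map is Lipschitz and uniformly close to the rescaled one, so the geodesic homotopy between them is Lipschitz. After further uniform subdivision, we may assume that $f:\mathbb R^n\to Y$ is simplicial and injective on every simplex. This fixes the constant $\beta$ of Lemma 4.

Below, $C,c,c_1$ are positive constants depending only on these data. The distance $d$ between $n$-simplices is measured in the dual graph.

There is $\eta>0$ such that
$$\sum_\sigma\operatorname{sgn}(\sigma)\Psi(\sigma)\ge c\sum_\sigma\Psi(\sigma)\tag{7}$$
for every positive summable function $\Psi$ on the $n$-simplices of $\mathbb R^n$ whose logarithm is $\eta$-Lipschitz. To see this, take a smooth form $\omega$ with integral one on each $n$-simplex of $N$, so that $\int_\sigma f^*\omega=\operatorname{sgn}\sigma$. Cut $\mathbb R^n$ into large grid cubes of a fixed size. In each cube the mean of the signs is at least $2c$. For small $\eta$, the function $\Psi$ is nearly constant on each cube, and (7) follows.

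We will choose $\varepsilon\le\min(1,\eta/2)$, then $\delta\le\varepsilon$, then an integer $R$. The blocks are the grid cubes of side $R$, and two blocks are neighbours if they touch. Finally, Lemma 4 gives $g$ close to $f$ such that, for each $y$, each block has at most $\beta$ simplices with $y\in g(\partial\sigma)$.

Fix $y$ and a nonempty $S$ as in (4). Let $\mathcal N$ be the set of negative simplices in blocks of $S$ whose $g$-image contains $y$. Thus $|\mathcal N|=\sum_{q\in S}\nu_q(y)$.

Choose $y'$ very near $y$ and outside the images of the $(n-1)$-skeleton under $f$ and $g$. Let $\tau_0$ be an $n$-simplex of $Y$ containing $y'$. Put
$$\psi(\sigma)=e^{-\delta d(\sigma,\mathcal N)},\qquad\varphi(\tau)=e^{-\varepsilon d(\tau,\tau_0)},\qquad \mathcal I=\sum_\sigma\psi(\sigma)\varphi(f\sigma).$$
Since $Y$ has polynomial growth of degree $k$,
$$Z:=\sup_{\tau'}\sum_\tau e^{-\varepsilon d(\tau,\tau')}\le C\varepsilon^{-k}.$$

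### Positivity on a single fibre

For each $n$-simplex $\tau$ of $Y$, let
$$m(\tau)=\sum_{f\sigma=\tau}\operatorname{sgn}(\sigma)\psi(\sigma),\qquad a(\tau)=\sum_{f\sigma=\tau}\psi(\sigma).$$
Then $\sum\varphi a=\mathcal I$. Applying (7) to $\Psi=\psi\cdot(\varphi\circ f)$ gives $\sum\varphi m\ge c\mathcal I$.

Let $\tau,\tau'$ be adjacent. The simplices over $\tau$ or $\tau'$ fall into pairs $\sigma,\sigma'$ sharing a face over $\tau\cap\tau'$. The members of a pair have either the same image and opposite signs, or different images and the same sign. So each pair contributes $\pm(\psi(\sigma)-\psi(\sigma'))$ to $m(\tau)-m(\tau')$. Therefore
$$|m(\tau)-m(\tau')|\le\delta\bigl(a(\tau)+a(\tau')\bigr).$$

For each $\tau$, choose a geodesic $[\tau_0,\tau]$ in the dual graph. If $\tau'$ lies on it, then $\varphi(\tau)=\varphi(\tau')e^{-\varepsilon d(\tau',\tau)}$. Hence
$$\sum_\tau\varphi(\tau)\,|m(\tau)-m(\tau_0)|\le2\delta\sum_\tau\varphi(\tau)\sum_{\tau'\in[\tau_0,\tau]}a(\tau')\le2\delta Z\mathcal I.$$
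As $\sum\varphi\le Z$, we conclude for $\delta<c/(2Z)$ that
$$m(\tau_0)\ge(c/Z-2\delta)\,\mathcal I.\tag{8}$$

### Passing from $f$ to $g$

Let
$$m'=\sum_{\sigma:\,y'\in g(\sigma)}\operatorname{sgn}(\sigma)\psi(\sigma).$$
Choose a vertex $v$ of $\tau_0$ at which $y'$ has barycentric coordinate at least $1/(n+1)$. If $g$ is close enough to $f$, independently of $y'$, the short homotopy from $f$ to $g$ attains $y'$ only in the open stars of vertices of $f^{-1}(v)$. These open stars are disjoint. On each of them, $f$ and $g$ have the same degree over $y'$.

On such a star, $\psi$ varies by a factor at most $1+C\delta$, and $\varphi\circ f\ge1/C$. It follows that $|m'-m(\tau_0)|\le C\delta\mathcal I$. Choose $\delta$ small in terms of $\varepsilon$. Then (8) gives
$$m'\ge c\,\mathcal I/(2Z).$$

Every simplex within distance $1/\varepsilon$ of $\mathcal N$ contributes at least $1/C$ to $\mathcal I$. So $\mathcal I\ge|\mathcal N|/C$. Next, choose one member of $\mathcal N$ in each block of $S$. If $R\ge C/\varepsilon$, the balls of radius $1/\varepsilon$ about these members have overlap at most $3^n$. So also $\mathcal I\ge\varepsilon^{-n}|S|/C$. Together these estimates give
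$$m'\ge c_1\varepsilon^k|\mathcal N|+c_1\varepsilon^{k-n}|S|.\tag{9}$$

### Hall's condition

Simplices outside the blocks of $S^+$ have Euclidean distance at least $R$ from $\mathcal N$. Their total $\psi$-weight is at most $\theta(R)|\mathcal N|$, where $\theta(R)$ is independent of $y$ and $S$ and tends to zero as $R\to\infty$ with $\delta$ fixed. Choose $R$ so that $\theta(R)\le c_1\varepsilon^k$.

Let $P$ count the positive simplices in $S^+$ whose $g$-image contains $y'$. Let $Q$ count the members of $\mathcal N$ with this property. Since $\psi\le1$, with equality on $\mathcal N$,
$$m'\le P-Q+\theta(R)|\mathcal N|.$$
If $y'$ is close enough to $y$, the choice of $g$ gives
$$P\le\sum_{q\in S^+}p_q(y)+3^n\beta|S|,\qquad Q\ge|\mathcal N|-\beta|S|.$$
Combining these with (9), we obtain
$$\sum_{q\in S^+}p_q(y)-\sum_{q\in S}\nu_q(y)\ge\bigl(c_1\varepsilon^{k-n}-(3^n+1)\beta\bigr)|S|.$$
Because $k<n$, we may choose $\varepsilon$ at the outset so that the bracket is at least $A$. This proves (4).

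Propositions 2 and 1 now give a uniform PL branched covering $\mathbb R^n\to N$, which is BLD. The converse implication was noted in the introduction. ∎

## 7. Proofs of Theorem A and Corollary D

We use the following case of Manin's shadowing principle [Ma, Theorem 4.1].

> Let $N$ be closed and simply connected, with minimal model $m_N:\mathcal M\to\Omega^*(N)$. Fix generators of $\mathcal M$ in degrees at most $n$. Let $X$ be a finite $n$-complex with the standard metric. Let $\phi:\mathcal M\to\Omega^*(X)$ be a homomorphism of differential graded algebras that is homotopic to $f^*m_N$ for some map $f:X\to N$. Suppose that $\phi$ sends the generators to forms of sup norm at most $L$.
>
> Then there are a $C$-Lipschitz map $g:X\to N$ and an algebraic homotopy $\Phi$ between $g^*m_N$ and $\phi$ that sends the generators to forms on $X\times[0,1]$ of sup norm at most $C$. The constant $C$ depends on $L$, $n$ and the model, but not on $X$.

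**Proof of Theorem A.** Properties (1)–(3) pass in both directions between a manifold and its finite covers. So we may assume that $N$ is simply connected. Property (1) implies (2) and (3). Each of these implies (4), by [HP] and [BGM] respectively.

Assume (4). Formality gives a quasi-isomorphism $\mathcal M\to H^*(N;\mathbb R)$. Compose it with the embedding in $\Lambda^*\mathbb R^n$, viewed as the algebra of constant forms. This gives a homomorphism $\phi:\mathcal M\to\Omega^*(\mathbb R^n)$.

Choose a closed element $z\in\mathcal M^n$ such that $m_N(z)$ is cohomologous to $\mathrm{vol}$. Then $\phi(z)$ is a nonzero constant $n$-form. After a reflection, it is positive.

The cube $X_j=[-j,j]^n$ is contractible, so $\phi|X_j$ is homotopic to the homomorphism induced by a constant map. The shadowing principle gives maps $g_j:X_j\to N$ and homotopies $\Phi_j$, with bounds independent of $j$.

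Since $z$ is a polynomial in the generators, the forms $\Phi_j(z)$ are uniformly bounded. Integrating them over $[0,1]$ shows that $g_j^*\mathrm{vol}-\phi(z)$ has a primitive bounded independently of $j$. By Stokes' theorem,
$$\int_{B(x,r)}g_j^*\mathrm{vol}\ge cr^n-Cr^{n-1}\qquad\text{whenever }B(x,r)\subset X_j.$$

A subsequence of the $g_j$ converges locally uniformly to a Lipschitz map $\mathbb R^n\to N$. The inequality passes to the limit by weak continuity of Jacobians. Hence $N$ is uniformly elliptic, and Theorem B shows that it is BLD-elliptic. ∎

**Proof of Corollary D.** Closed simply connected manifolds of dimension at most six are formal, so Theorem A applies in parts 1 and 2.

(1) The wedge product on $\Lambda^2\mathbb R^4$ has signature $(3,3)$. Hence the cohomology embeds exactly when $b_2^\pm\le3$.

(2) All products of classes in $H^2$ vanish. A subspace of $\Lambda^2\mathbb R^5$ on which all products vanish consists of decomposable forms. It therefore lies in some $v\wedge\mathbb R^5$, or in some $\Lambda^2W$ with $\dim W=3$, and has dimension at most four. Conversely, if $b_2\le4$, embed $H^2$ in $v\wedge\mathbb R^5$ and send the dual basis of $H^3$ to dual 3-forms.

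(3) Simply connected rational homology spheres are formal, and their cohomology embeds. On a compact symmetric space, harmonic forms are parallel. They therefore form an algebra, which proves formality. Evaluation at a point embeds this algebra in $\Lambda^*\mathbb R^n$.

(4) Berdnikov, Guth and Manin [BGM, Remark 5.2] construct a simply connected, formal, elliptic 9-manifold that receives no map of nonzero degree from $T^9$; see also [MP, §1.3 and §1.7]. Apply Theorem A.

(5) Let $\Sigma_0$ be $\Sigma$ minus an open ball. It is simply connected and rationally acyclic, so its homotopy groups are finite. Let $e$ be the order of the boundary sphere in $\pi_{n-1}(\Sigma_0)$.

The winding map $(r,\vartheta,u)\mapsto(r,e\vartheta,u)$ of $S^k$, in cylindrical coordinates, induces a self-map of $P=T^{n-k}\times S^k$ of degree $e$. A small ball $D$ about a point with $r=0$ is its own full preimage, and the map has degree $e$ on $\partial D$. Keep the map outside $D$, and extend it over $D$ into $\Sigma_0$. This gives a map $P\to P\#\Sigma$ of degree $e$.

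Since $T^n$ maps to $P$ with degree one, $P\#\Sigma$ is uniformly elliptic. Apply Theorem B. ∎
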